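# Rank controls Heegaard genus: sweepouts of hyperbolic 3-manifolds and degree-one maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** A closed hyperbolic 3-manifold whose fundamental group has rank $r$ can be swept out by surfaces of area at most $4\pi r$. We deduce that its Heegaard genus is bounded by a function of $r$ alone, and by a linear function if the manifold is non-Haken. It also follows that congruence towers have positive rank gradient, and that closed arithmetic hyperbolic 3-manifold groups do not have fixed price. Finally, we disprove the conjecture that degree-one maps cannot increase Heegaard genus, and show that it holds up to a universal factor when the target is small.

## 1. Introduction

All 3-manifolds are orientable, and closed ones are connected. Write $g(N)$ for the Heegaard genus of $N$ and $r(N)$ for the rank of $\pi_1N$. Following Boileau and Wang [BW2], a closed 3-manifold is *small* if it is irreducible and contains no two-sided incompressible surface of positive genus.

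A degree-one map $M\to N$ is surjective on $\pi_1$, so $r(N)\le r(M)\le g(M)$. Two old questions lie behind [BW2].

1. Does a degree-one map $M\to N$ force $g(N)\le g(M)$?
2. To what extent does $r(N)$ control $g(N)$?

### Previous results

A positive answer to the first question is Conjecture 1.1 of [Li2]. There Li proves it for maps that pinch the exterior of a knot in a homology sphere to a solid torus.

For the second question, Boileau and Zieschang [BZ] found Seifert manifolds with rank 2 and genus 3. The difference $g-r$ is unbounded for graph manifolds [SW] and for hyperbolic manifolds [Li1]. In the other direction, the best results for closed hyperbolic manifolds are these.

- Biringer and Souto [BS] bound the genus in terms of the rank *and a lower bound on the injectivity radius*.
- Zevenbergen [Ze] shows that genus equals rank for all but finitely many *arithmetic* manifolds of each rank. He records as open whether the genus of a hyperbolic 3-manifold is bounded by any function of its rank.

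Lackenby [La] bounds the Cheeger constant times the volume in terms of the genus. Bachman, Cooper and White [BCW] bound the radius of every embedded ball in terms of the genus, and ask for a bound in terms of the rank.

### New results

**Theorem A.** *There is a universal constant $C$ such that:*

1. *$g(N)\le C\,r(N)$ for every small 3-manifold $N$;*
2. *$g(N)\le C^{\,r(N)}$ for every closed hyperbolic 3-manifold $N$.*

The main step is the following theorem. Here $|X|$ is the volume of $X$ and $P(X)$ is its perimeter.

**Theorem B.** *Let $N$ be a closed hyperbolic 3-manifold. Suppose that $\pi_1N$, or a subgroup of finite index in it, is generated by $r$ elements. For every $\delta>0$ there are sets $\emptyset=X_0\subset X_1\subset\dots\subset X_n=N$ with*
$$P(X_i)\le 4\pi r,\qquad |X_{i+1}\setminus X_i|\le\delta .$$

**Corollary C.** *Let $N$ be a closed hyperbolic 3-manifold with Cheeger constant $h(N)$.*

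1. *$h(N)\operatorname{vol}(N)\le 8\pi\, r(N)$.*
2. *If $N$ contains an embedded hyperbolic ball of radius $R$, then $\cosh R\le 2r(N)+1$.*
3. *If $N_i\to N$ are finite covers with $\inf h(N_i)>0$, then $r(N_i)$ grows linearly in the degree. This applies to the congruence covers of an arithmetic $N$.*
4. *If $N$ is arithmetic, then $\pi_1N$ does not have fixed price.*

The link with fixed price is due to Abért and Nikolov [AN]. A group without fixed price, an amalgam of a free group with a direct product, was recently constructed in [OAI]. Part 4 gives cocompact lattices in $\mathrm{PSL}_2(\mathbb C)$ as examples.

By Theorem A, a degree-one map $M\to N$ gives $g(N)\le Cg(M)$ when $N$ is small, and $g(N)\le C^{g(M)}$ when $N$ is hyperbolic. The conjectured inequality itself is false.

**Theorem D.** *For every closed 3-manifold $N_0$ and every $k\ge1$, there is a closed 3-manifold $M$ with a degree-one map $M\to\#^kN_0$ and*
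$$g(M)\le k\,r(N_0)+g(N_0).$$
*In particular, there are degree-one maps $M\to N$ with $g(M)\le 2k+3$ and $g(N)=3k$.*

We do not obtain a linear genus bound for Haken hyperbolic manifolds, and the targets in our counterexamples are reducible.

### Idea of the proof of Theorem B

Start with a geodesic rose on the generators and attach geodesic triangles one at a time, without changing the abstract homotopy type. At each stage, enclose the image in a mean-convex domain $Z\subset N$, found by local minimization. The rose defines an $r$-generator subgroup of $\pi_1Z$. After a conformal change $Z$ is negatively curved, so this subgroup has a convex hull, and Gauss–Bonnet bounds the area of its boundary in terms of $r$. Projecting the hull gives a new enclosure of controlled area. Thus the area spent on successive triangles never accumulates.

### Facts about perimeter

Sets of finite perimeter are identified up to null sets. We use the following standard facts in a closed Riemannian 3-manifold; see [Ma], and [ZZ, §2] for (P4).

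- **(P1)** $P(X\cup Y)+P(X\cap Y)\le P(X)+P(Y)$.
- **(P2)** $P$ is lower semicontinuous in $L^1$, and its sublevel sets are compact.
- **(P3)** If $E$ is compact, then $P(E)\le\operatorname{area}(\partial E)$, the 2-dimensional Hausdorff measure of its topological boundary.
- **(P4)** Let $\psi$ be smooth. A set minimizing $P(X)-\int_X\psi$ under modifications in small balls is a compact smooth domain whose boundary has mean curvature $\psi$.

Our sign convention gives small balls positive mean curvature. *Mean-convex* will always mean that the mean curvature is strictly positive.

## 2. Enclosing a straight complex

Let $N=\mathbb H^3/\Gamma$ be closed, with metric $ds^2$. A *straight complex* is a finite 2-complex $K$ with one vertex and triangular 2-cells, together with a map $f:K\to N$ of the following kind. Each edge maps to a geodesic loop. Each 2-cell maps to a possibly degenerate geodesic triangle, parametrized as the geodesic cone from a corner over the opposite side.

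**Proposition 2.1.** *Let $f:K\to N$ be a straight complex such that $\pi_1K$ is generated by $r$ elements and $f_*\pi_1K\ne1$. Let $Z\subsetneq N$ be a compact smooth mean-convex domain with $f(K)\subset\operatorname{int}Z$. For every $\varepsilon>0$ there is a compact set $E\subset Z$ with*
$$f(K)\subset\operatorname{int}E,\qquad \operatorname{area}(\partial E)<4\pi r-2\pi+\varepsilon .$$

We may replace $Z$ by its component containing $f(K)$. The proof uses two lemmas. The first is a smooth counterpart of the curvature bound for manifolds with boundary in [ABB].

**Lemma 2.2.** *There is a smooth function $u$ on $\operatorname{int}Z$, vanishing near $f(K)$, such that $e^{2u}ds^2$ is complete, has pinched negative curvature, and satisfies $\sec\le-e^{-2u}$. Moreover, removing a thin collar from $Z$ leaves a compact domain whose boundary is strictly convex in this metric.*

*Proof.* Let $t=-\operatorname{dist}(\cdot,\partial Z)$. Choose $a,b>0$ with $ab<1$ so that the collar $\{-a\le t\le0\}$ misses $f(K)$, and on this collar $t$ is smooth, $\Delta t>0$ and $\|\nabla^2t\|\le b$.

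Let $\beta$ be a smooth nondecreasing function equal to $0$ near $-a$ and to $1$ near $0$. Define $\phi$ by $\phi(-a)=0$ and $\phi'(t)=\beta(t)/|t|$. Then $\phi'\ge0$ and $\phi''\ge\phi'/|t|\ge b\phi'$. Put $u=\phi(t)$ on the collar and $u=0$ elsewhere.

For a tangent plane $\Pi$ with hyperbolic unit normal $n$, the curvature of the new metric is given by
$$e^{2u}\sec(\Pi)=-1-\operatorname{tr}_\Pi\nabla^2u-\langle\nabla u,n\rangle^2. \tag{1}$$
Put $\theta=1-\langle\nabla t,n\rangle^2$. Since $\nabla^2t(\nabla t,\cdot)=0$, we have $|\nabla^2t(n,n)|\le b\theta$. Hence
$$\operatorname{tr}_\Pi\nabla^2u=\phi''\theta+\phi'\bigl(\Delta t-\nabla^2t(n,n)\bigr)\ge(\phi''-b\phi')\theta+\phi'\Delta t\ge0 .$$
This proves $\sec\le-e^{-2u}$.

Near $\partial Z$ we have $e^u=c/|t|$ for a constant $c>0$, so the metric is complete. There the right side of (1) is $-t^{-2}+O(|t|^{-1})$. Thus $\sec\to-c^{-2}$ at $\partial Z$, which gives pinching.

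Finally, for small $\eta$, the level set $t=-\eta$ has new principal curvatures $e^{-u}(k_i+1/\eta)>0$, where $k_i$ are its hyperbolic principal curvatures. ∎

The second lemma adapts Kleiner's convex hull argument [Kl].

**Lemma 2.3.** *Let $\widetilde X$ be a complete simply connected negatively curved 3-manifold. Let $H\ne1$ be an $r$-generator group acting freely and properly on it by orientation-preserving isometries. Let $\widetilde Y$ be the closed convex hull of an orbit $H\tilde p$, and suppose $Y=\widetilde Y/H$ is compact. Let $Y_s$ be the closed $s$-neighbourhood of $Y$ in $\widetilde X/H$, and let $S_s=\partial Y_s$. Then*
$$\limsup_{s\to0}\int_{S_s}-\sec(TS_s)\,dA\le4\pi r-2\pi .$$

*Proof.* We may assume that $S_s$ is nonempty. The distance function from a closed convex set is locally $C^{1,1}$ outside that set [Wa]. So $S_s$ is a closed $C^{1,1}$ surface. Its shape operator $A_s$ is defined almost everywhere and is nonnegative.

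Since $\pi_1Y_s=H$, we have $\chi(S_s)=2\chi(Y_s)\ge2(1-r)$. The Gauss equation and Gauss–Bonnet, valid for $C^{1,1}$ surfaces by approximation, give
$$\int_{S_s}-\sec(TS_s)\,dA\le4\pi(r-1)+\int_{S_s}\det A_s\,dA .$$
It remains to show that the last integral has $\limsup$ at most $2\pi$.

Flowing along normal geodesics gives bi-Lipschitz homeomorphisms $F_s:S_1\to S_s$ for $0<s\le1$, and the nearest point projection $F_0:S_1\to Y$. Let $p\in Y$ be the image of $\tilde p$, and put $U=F_0^{-1}(p)$.

*The part over $p$.* At points of $F_s(U)$, the surface $S_s$ touches the ball $B(p,s)\subset Y_s$. So $0\le A_s\le(s^{-1}+O(1))I$ there. Since $\widetilde Y$ contains a nontrivial segment starting at $\tilde p$, the directions normal to $Y$ at $p$ lie in a hemisphere. Thus $F_s(U)$ has area at most $(2\pi+o(1))s^2$, and it contributes at most $2\pi+o(1)$ to the integral.

*The remaining part.* Let $x\in S_1\setminus U$ be a point where the unit normal is differentiable. Along the geodesic $s\mapsto F_s(x)$, in a parallel frame, $dF_s$ is the $2\times2$ Jacobi matrix $J(s)$ with $J(1)=I$ and $J'(1)=A_1(x)$. For $s>0$ it is invertible, and $S_s$ is twice differentiable at $F_s(x)$ with $A_s=J'(s)J(s)^{-1}$. Therefore
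$$\int_{S_s\setminus F_s(U)}\det A_s\,dA=\int_{S_1\setminus U}\det J'(s)\,dA .$$
The matrices $J'(s)$ are bounded uniformly in $x$ and in $s\in[0,1]$. By dominated convergence, it suffices to show that $\det J'(0)=0$.

Suppose not. Then $J(s)J'(s)^{-1}$ stays bounded as $s\to0$. So there is $c>0$ with $A_s\ge2cI$ at $F_s(x)$ for all small $s$. Lift to $\widetilde X$, and write $x_s=F_s(x)$ and $q=F_0(x)\notin H\tilde p$.

Choose a smooth surface $\Sigma$ tangent to $S_s$ at $x_s$, with shape operator $cI$ there. Take $s$ small in terms of $c$ and the ambient curvature. By the Riccati equation, the inward parallel surfaces of $\Sigma$ are then nonsingular and strictly convex along $[q,x_s]$. The outward signed distance $\sigma$ from $\Sigma$, defined by the normal exponential map, is therefore smooth near this segment. It satisfies $\sigma(q)=-s$, and $e^\sigma$ has positive definite Hessian at $q$.

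Since $A_s>cI$, we have $\sigma\le0$ on $\widetilde Y_s$ near $x_s$. If $y\in\widetilde Y$ is near $q$, then flowing $y$ a distance $s$ along $\nabla\sigma$ gives a point of $\widetilde Y_s$ near $x_s$. Hence $\sigma(y)\le-s$. So $e^\sigma|_{\widetilde Y}$ has a local maximum at $q$.

For small $\eta>0$, the function $v=e^\sigma-\eta\operatorname{dist}(\cdot,q)^2$ is convex on a small closed ball $B$ about $q$ that misses $H\tilde p$. There is a constant $a<v(q)$ with $v<a$ on $\widetilde Y\cap\partial B$. Define a function on $\widetilde Y$ to be $\max(v,a)$ in $B$ and $a$ outside $B$. It is locally convex, hence convex. Its minimum set is closed and convex, contains $H\tilde p$, and omits $q$. This contradicts the definition of $\widetilde Y$. ∎

*Proof of Proposition 2.1.* Let $X$ be $\operatorname{int}Z$ with the metric of Lemma 2.2. Let $H$ be the image of $\pi_1K$ **in $\pi_1Z$**. Lift $f$ to a map of universal covers $\widetilde K\to\widetilde X$. The vertices map onto an orbit $H\tilde p$. Let $\widetilde Y$ be its closed convex hull.

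We first check that $\widetilde Y/H$ is compact. By Lemma 2.2, $\pi_1Z$ acts cocompactly on a convex subset of $\widetilde X\cong\mathbb R^3$. Thus $\pi_1Z$ is word-hyperbolic and $Z$ is irreducible. We now use three known results.

- Since $\partial Z\neq\emptyset$, Thurston's hyperbolization theorem realizes $\pi_1Z$ as a convex cocompact Kleinian group of infinite covolume.
- By another theorem of Thurston [Mo, Proposition 7.1], every finitely generated subgroup of such a group is convex cocompact. Hence $H$ is quasiconvex in $\pi_1Z$, and $H\tilde p$ is quasiconvex in $\widetilde X$.
- In a complete simply connected manifold of pinched negative curvature, the convex hull of a quasiconvex set lies in a bounded neighbourhood of that set [Bo1, §2.5].

So $\widetilde Y/H$ is compact and Lemma 2.3 applies.

The two metrics agree near $f(K)$. Hence the edges of $\widetilde K$ map to geodesics of $\widetilde X$, and so into $\widetilde Y$. The triangles are geodesic cones, so they also map into $\widetilde Y$.

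Let $E$ be the image of $Y_s$ under the covering $\widetilde X/H\to X$. This map is open. So $f(K)\subset\operatorname{int}E$, and $\partial E$ lies in the image of $S_s$. Writing $dA$ for area in the new metric, the hyperbolic area of $\partial E$ satisfies
$$\operatorname{area}(\partial E)\le\int_{S_s}e^{-2u}\,dA\le\int_{S_s}-\sec(TS_s)\,dA .$$
Now take $s$ small. ∎

## 3. Proof of Theorem B and Corollary C

Fix $\delta>0$. Call a set *reachable* if it is the last term of a finite sequence $\emptyset=X_0,X_1,\dots,X_n$ with
$$P(X_i)\le4\pi r,\qquad |X_{i+1}\setminus X_i|<\delta .$$
The sequence need not be nested, and a step may remove any amount of volume. By (P2), the family $\mathcal R$ of reachable sets is closed in $L^1$, hence compact.

**Lemma 3.1.** *Let $E\in\mathcal R$ be compact with $P(E)<4\pi r$, and let $O\subset\operatorname{int}E$ be compact and nonempty. Then either $N\in\mathcal R$, or $\mathcal R$ contains a compact smooth mean-convex domain $Z\ne N$ with $O\subset\operatorname{int}Z$.*

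*Proof.* Choose $\lambda>0$ with $P(E)+\lambda|N|<4\pi r$. Choose $\rho>0$ so that all balls of radius $2\rho$ centred in $O$ are embedded, lie in $E$, and have volume less than $\delta$. Choose a smooth function $\psi>0$ that equals $\lambda$ outside $E$ and exceeds $3\coth\rho$ on the $\rho$-neighbourhood of $O$. Let $Z$ minimize
$$\mathcal J(X)=P(X)-\int_X\psi$$
over $\mathcal R$.

Any set $X$ with $\mathcal J(X)\le\mathcal J(E)$ satisfies $P(X)\le P(E)+\lambda|N|<4\pi r$. So a set with $\mathcal J(X)<\mathcal J(Z)$ and $|X\setminus Z|<\delta$ would be reachable, which is impossible. That is,
$$\mathcal J(X)\ge\mathcal J(Z)\quad\text{whenever }|X\setminus Z|<\delta. \tag{2}$$
By (P4), $Z$ is a smooth domain whose boundary, if nonempty, has mean curvature $\psi>0$.

Let $B=B(x,\rho)$ with $x\in O$. On $B$, the vector field $\nabla\cosh\operatorname{dist}(x,\cdot)/\sinh\rho$ has norm at most 1 and divergence at most $3\coth\rho$. On $\partial B$ it is the outward unit normal. By (P1) and the divergence theorem,
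$$P(Z\cup B)-P(Z)\le P(B)-P(Z\cap B)\le3\coth\rho\,|B\setminus Z| .$$
Applying (2) to $Z\cup B$ gives $|B\setminus Z|=0$. Thus $O\subset\operatorname{int}Z$. ∎

*Proof of Theorem B.* Let $\Gamma_0\le\Gamma$ have finite index and be generated by $\gamma_1,\dots,\gamma_r$. Fix $o\in\mathbb H^3$. The convex hull of $\Gamma_0o$ is all of $\mathbb H^3$. So there are finitely many geodesic tetrahedra $\Delta_1,\dots,\Delta_\ell$ with vertices in $\Gamma_0o$ whose projections cover $N$.

**Step 1: a sequence of straight complexes.** Let $K_0$ be the rose whose edges map to the projections of the segments $[o,\gamma_io]$. Suppose a straight complex has oriented edges representing $\gamma$ and $\gamma'$. We may attach the triangle with vertices $o,\gamma o,\gamma\gamma'o$ along these two edges, with a *new* third edge representing $\gamma\gamma'$. This does not change the homotopy type.

Repeating this operation, we can produce an edge representing any element of $\Gamma_0$, and then any triangle with vertices in $\Gamma_0o$. So there is a sequence $K_0\subset\dots\subset K_m$ of such attachments for which $f(K_m)$ contains the projection of every face of every $\Delta_j$. Each $\pi_1K_i$ is free of rank $r$. Choose $\varepsilon\in(0,\pi)$ so that all $m$ triangles have area less than $\pi-\varepsilon$.

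**Step 2: enclosing the complexes.** Suppose, for a contradiction, that $N\notin\mathcal R$. We construct compact sets $E_i\in\mathcal R$ with
$$f(K_i)\subset\operatorname{int}E_i,\qquad\operatorname{area}(\partial E_i)<4\pi r-2\pi+\varepsilon .$$
For $E_0$, take a thin neighbourhood of $f(K_0)$.

Given $E_i$, let $U$ be the projection of a thin closed neighbourhood in $\mathbb H^3$ of the next triangle. We can arrange that $|U|<\delta$ and $\operatorname{area}(\partial U)<2\pi-\varepsilon$. Then $E_i\cup U$ has perimeter less than $4\pi r$, is reachable, and contains $f(K_{i+1})$ in its interior.

Lemma 3.1 gives a reachable mean-convex domain $Z\ne N$ with $f(K_{i+1})\subset\operatorname{int}Z$. Proposition 2.1 then gives $E_{i+1}\subset Z$ with the required area bound. It is reachable because passing from $Z$ to $E_{i+1}$ adds no volume.

**Step 3: filling the tetrahedra.** Add the projections of $\Delta_1,\dots,\Delta_\ell$ to $E_m$, one at a time. Add a tetrahedron $abcd$ gradually, through the tetrahedra $abcx$ with $x$ moving from $c$ to $d$.

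All faces of $abcx$ other than $abx$ project into $\operatorname{int}E_m$. So throughout this process the boundary area is at most $\operatorname{area}(\partial E_m)+\pi<4\pi r$. The sets increase, their volume varies continuously, and the last one is $N$. This contradicts the assumption of Step 2. Hence $N\in\mathcal R$.

**Step 4: nesting.** We use the uncrossing argument from graph searching [BiS]. Consider sequences $\emptyset=X_0,\dots,X_n=N$ with $P(X_i)\le4\pi r$ and $|X_{i+1}\setminus X_i|\le\delta$. Fix an $n$ for which one exists. By (P2), we can choose one that minimizes $\sum P(X_i)$ and, subject to that, minimizes $\sum|X_i|$.

Suppose $|X_i\setminus X_{i+1}|>0$. Replacing $X_{i+1}$ by $X_i\cup X_{i+1}$ preserves the volume conditions. So minimality gives $P(X_i\cup X_{i+1})\ge P(X_{i+1})$, and (P1) gives $P(X_i\cap X_{i+1})\le P(X_i)$. Replacing $X_i$ by $X_i\cap X_{i+1}$ therefore preserves all the conditions, does not increase the first sum, and decreases the second. This is a contradiction, so the sequence is nested. ∎

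*Proof of Corollary C.* Let $\delta\to0$ in Theorem B and use (P2). For any measurable $B\subset N$, we obtain a set $X$ with $P(X)\le4\pi r(N)$ and $|X\cap B|=|B|/2$.

Taking $B=N$ gives part 1. A surface bisecting a hyperbolic ball of radius $R$ has area at least $2\pi(\cosh R-1)$ by [BCW], which gives part 2.

In part 3, the lower bound follows from part 1 and the upper bound from Schreier's formula. Congruence covers of an arithmetic manifold have Cheeger constants bounded away from zero, by property $(\tau)$; see [La, AN].

For part 4, let $(\Gamma_i)$ be a descending chain of finite-index normal subgroups with trivial intersection. By [AN, Theorem 1], the associated free profinite action has cost
$$1+\lim_i\frac{\operatorname{rank}\Gamma_i-1}{[\Gamma:\Gamma_i]} .$$
By part 3, this exceeds 1 for a congruence chain. On the other hand, $N$ virtually fibres [Ag], so $\Gamma$ has subgroups of bounded rank and arbitrarily large finite index. By Schreier's formula, a chain that eventually lies in each of these subgroups gives cost 1. ∎

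## 4. From area to genus

In this section, the constants in $O(\cdot)$ are universal. A *level* of a handle decomposition is the boundary of the union of an initial segment of its handles. The genus of a disconnected surface is the sum of the genera of its components. The passage from vertex orderings to thin position below is in the spirit of [HSW].

**Proposition 4.1.** *Under the hypotheses of Theorem B, $N$ has a handle decomposition all of whose levels have genus $O(r)$.*

*Proof.* We use the usual Jørgensen–Thurston decomposition. Fix $\mu$ equal to half a Margulis constant. Remove from $N$ the interiors of those tubes of the $\mu$-thin part that have radius at least 1, and call the result $N'$.

The injectivity radius of $N$ is uniformly bounded below on $N'$. The boundary tori of $N'$ have uniformly bounded principal curvatures and uniform collars. Thus $N'$ has uniformly bounded geometry, and so it has a triangulation whose simplices are uniformly bilipschitz to standard ones [Bo2].

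Fix a universal $L\ge1$ such that all edges have length at most $L$ and the balls $B_v=B(v,1/L)$ about the vertices are embedded in $N$. Let $\beta$ be their common volume. By volume comparison, a ball of bounded radius meets $O(1)$ simplices.

*Ordering the vertices.* Apply Theorem B with $\delta=\beta/4$. For a vertex $v$, let $i(v)$ be the least $i$ with $|X_i\cap B_v|\ge\beta/2$. List the vertices as $v_1,v_2,\dots$ with $i(v_j)$ nondecreasing. We claim that, for each $j$, only $O(r)$ edges join $\{v_1,\dots,v_j\}$ to the remaining vertices.

Let $vv'$ be such an edge, with $v$ the earlier vertex, and put $X=X_{i(v_j)}$. Then
$$|X\cap B_v|\ge\beta/2,\qquad |B_{v'}\setminus X|\ge\beta/4 .$$
Consider the ball of radius $L+1$ in $\mathbb H^3$ about a lift of $v$. By the relative isoperimetric inequality, the preimage of $X$ has perimeter uniformly bounded below in this ball. The ball projects to $N$ with multiplicity $O(1)$, because $B_v$ is embedded. So $X$ has perimeter at least a universal $c>0$ in $B(v,L+1)$. These balls, one for each edge, overlap with multiplicity $O(1)$. Since $P(X)\le4\pi r$, the claim follows.

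*Building the handles.* Let $D_v$ be the closed star of $v$ in the barycentric subdivision of $N'$. It is a 3-ball. The union $D_{v_1}\cup\dots\cup D_{v_j}$ is a regular neighbourhood in $N'$ of the full subcomplex spanned by these vertices. Let $W_j$ be this union, together with every removed solid torus whose whole boundary it contains.

The surface $\partial W_j$ has two parts. One consists of the 2-cells dual to the edges in the claim, and has $O(r)$ triangles. The other consists of subsurfaces of the boundary tori, each with nonempty boundary, attached along $O(r)$ circles in total. Hence $\partial W_j$ has genus $O(r)$.

To pass from $W_{j-1}$ to $W_j$, we attach a ball along a subsurface of bounded complexity, and then possibly one solid torus along its whole boundary. This amounts to attaching $O(1)$ handles. Each handle changes the genus of the boundary by at most one. ∎

We now apply thin position. Scharlemann and Thompson [ST] assign to each thick level the sum of $2\,\mathrm{genus}-1$ over its non-sphere components, and minimize the decreasing list of these numbers lexicographically. In particular, the largest number is minimized. They show that the thin levels of a minimizer are incompressible and contain no inessential spheres. Proposition 4.1 therefore gives the following.

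**Corollary 4.2.** *Under the hypotheses of Theorem B, there are a number $w=O(r)$ and a possibly empty family $\mathcal F$ of disjoint, connected, two-sided incompressible surfaces in $N$ such that each surface has genus at most $w$, and each piece of $N$ cut along $\mathcal F$ has a Heegaard splitting of genus at most $w$.*

*Proof of Theorem A(1).* If $N$ is small and hyperbolic, then $\mathcal F$ is empty, so $g(N)\le w=O(r(N))$. By geometrization, every other small manifold is a Seifert manifold of genus at most 2, and $r(N)=0$ only for $S^3$. ∎

For small hyperbolic $N$, this argument allows $r$ to be the rank of any finite-index subgroup. So $g(N)\le Cg(M)$ holds for every map $M\to N$ of nonzero degree.

## 5. Counting incompressible surfaces

**Proposition 5.1.** *Let $N=\mathbb H^3/\Gamma$ be closed, with $r=r(N)$. Let $\mathcal F$ consist of $m\ge1$ disjoint, connected, two-sided incompressible surfaces of genus at most $w$. If no complementary piece is a product, then $m\le2^{3w}r$.*

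By Thurston and Bonahon [Bon], each surface is quasi-Fuchsian, a fibre, or a semi-fibre. In the last two cases, any other member of $\mathcal F$ would be parallel to it, so $m=1$. We therefore assume that all the surfaces are quasi-Fuchsian.

Let $T$ be the tree dual to the preimage of $\mathcal F$ in $\mathbb H^3$. The group $\Gamma$ acts on it without inversions and with finitely generated stabilizers. No vertex stabilizer fixes an edge. Indeed, otherwise a boundary component of some piece would carry the fundamental group of that piece, making it a product [He, Chapter 10]. It follows that $T$ has no proper invariant subtree, since the stabilizer of a vertex outside such a subtree would fix the first edge towards it.

For $A\le\Gamma$, let $\operatorname{Fix}A$ be the set of *edges* of $T$ fixed by $A$.

**Lemma 5.2.** *A strictly decreasing chain of nonempty sets of the form $\operatorname{Fix}A$ has at most $3w$ terms.*

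*Proof.* Take a finite chain, and replace each $A$ by the pointwise stabilizer of $\operatorname{Fix}A$. Let $e$ be an edge in the smallest set. We obtain a strictly increasing chain of subgroups of $\Gamma_e=\pi_1F$, for some $F\in\mathcal F$. Write $\Lambda(\cdot)$ for limit sets in the sphere at infinity.

Let $A$ belong to the chain, and let $\gamma\in\Gamma_e\setminus A$. Then some $e'\in\operatorname{Fix}A$ has $\gamma e'\ne e'$. Let $D$ be the open Jordan disc bounded by $\Lambda(\Gamma_e)$ on the side of $e'$. Let $D'\subset D$ be the open Jordan disc bounded by $\Lambda(\Gamma_{e'})$ on the side away from $e$. The edges $e'$ and $\gamma e'$ are distinct, on the same side of $e$, and equidistant from $e$. So the half-trees beyond them are disjoint, and
$$\gamma D=D,\qquad D'\cap\gamma D'=\emptyset,\qquad\Lambda(A)\subset\partial D\cap\partial D'. \tag{3}$$

*Cyclic terms.* Suppose $1\ne A\lneq\langle\gamma\rangle$. Then there are finitely many distinct discs $\gamma^iD'$, and they are disjoint. Each contains an arc joining the two fixed points of $\gamma$, so they are linearly ordered across $D$. The element $\gamma$ preserves this order, and so fixes each disc. This contradicts (3). Hence the chain has at most one nontrivial cyclic term.

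*Noncyclic terms.* Give $F$ a hyperbolic metric, and identify $\Lambda(\Gamma_e)$ equivariantly with $\partial\mathbb H^2$. For noncyclic $A$ the set $\Lambda(A)$ is perfect. Let $U_A\subset\mathbb H^2$ be the interior of its convex hull.

By (3), if $\gamma\in\Gamma_e\setminus A$, then no pair of points of $\Lambda(A)$ links a pair of points of $\gamma\Lambda(A)$. Hence $\gamma U_A\cap U_A=\emptyset$. Thus $A$ is the stabilizer of $U_A$, and $U_A/A$ embeds in $F$. In particular $U_A/A$ has finite area, so the boundary geodesics of $U_A$ project to simple closed geodesics.

If $A<B$ are consecutive noncyclic terms, then $U_A\subsetneq U_B$. So some boundary geodesic of $U_A$ lies in $U_B$. Its projection lies in the image of $U_B$ and misses the image of $U_A$. The simple closed geodesics obtained in this way along the chain are therefore pairwise disjoint, and there are at most $3w-3$ of them.

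So there are at most $3w-2$ noncyclic terms, one nontrivial cyclic term, and the trivial group. ∎

*Proof of Proposition 5.1.* We use Stallings folds, as in [BF], with weights in the spirit of Linnell's accessibility theorem and its extensions [We, Hi].

*Weights.* Set $\omega(A)=0$ if $\operatorname{Fix}A=\emptyset$. Otherwise set $\omega(A)=2^n$, where $n$ is the largest number of strict inclusions in a chain as in Lemma 5.2 that starts at $\operatorname{Fix}A$. Then $\omega$ is conjugation invariant and $\omega(1)\le2^{3w}$. A strict decrease of $\operatorname{Fix}$ at least halves $\omega$.

For subgroups $A\le A'$ and any subgroup $B$, we claim that
$$\omega(A')-\omega(\langle A',B\rangle)\le\omega(A)-\omega(\langle A,B\rangle). \tag{4}$$
If $\operatorname{Fix}A'=\operatorname{Fix}A$, the two sides are equal. If $\operatorname{Fix}\langle A,B\rangle=\operatorname{Fix}A$, both vanish. Otherwise the left side is at most $\omega(A)/2$ and the right side is at least $\omega(A)/2$.

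For a $\Gamma$-graph $G$ with finite quotient, define
$$\Phi(G)=\sum_{\text{edge orbits}}\omega(\Gamma_e)-\sum_{\text{vertex orbits}}\omega(\Gamma_v).$$
Since no vertex stabilizer of $T$ fixes an edge, $\Phi(T)\ge m$.

Subdivide a Cayley graph of $\Gamma$ on $r$ generators to obtain a graph $G_0$ with an equivariant map to $T$ that sends edges to edges. The action on $G_0$ is free, so $\Phi(G_0)=(r-1)\omega(1)$. The map is onto because $T$ has no proper invariant subtree. Orient $T$ invariantly and pull the orientation back.

*Folds.* A fold takes two edges $x,y$ with the same image in $T$ and a common initial or terminal vertex. It equivariantly identifies $x$ with $y$, and identifies their other endpoints $x',y'$.

Finitely many folds turn $G_0$ into $T$. Indeed, there are finitely many orbits and the stabilizers in $T$ are finitely generated, so $G_0\to T$ is obtained by equivariantly identifying finitely many pairs of vertices and edges. Two vertices with the same image are joined by a path whose image is a closed path in a tree. Cancelling its backtracks identifies them by finitely many folds. Once the vertices are identified, each pair of edges takes at most one more fold.

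It remains to show that a fold does not increase $\Phi$. Let $A\le A'$ be the stabilizers of $x,x'$, and let $B\le B'$ be those of $y,y'$.

- Suppose $y=\gamma x$. The edge sum drops by $\omega(A)-\omega(\langle A,\gamma\rangle)$. The vertex sum drops by $\omega(A')-\omega(\langle A',\gamma\rangle)$, which is no larger by (4).
- Suppose $x,y$ are in different orbits, and so are $x',y'$. The edge sum drops by $\omega(A)+\omega(B)-\omega(\langle A,B\rangle)$. The vertex sum drops by the same expression in $A',B'$, which is no larger by two applications of (4).
- Suppose $x,y$ are in different orbits but $x',y'$ are in the same orbit. The edge sum drops by at least $\omega(A)$. The vertex sum drops by at most $\omega(A')\le\omega(A)$.

Thus $m\le\Phi(T)\le\Phi(G_0)\le2^{3w}(r-1)$. ∎

*Proof of Theorem A(2).* Put $r=r(N)$, and take $\mathcal F$ and $w=O(r)$ from Corollary 4.2. If some piece is a product between two different members of $\mathcal F$, delete one of them. This only adds a collar to a neighbouring piece. After finitely many deletions, either $\mathcal F$ has at most one member or no piece is a product. In both cases $m=|\mathcal F|\le2^{3w}r$.

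Each piece has a Heegaard splitting of genus at most $w$. Tubing it to parallel copies of the boundary components on one side gives a splitting of genus at most $2w$ with the whole boundary on one side. So the piece can be built on a collar of its boundary using at most $2w$ one-handles.

A neighbourhood of each member of $\mathcal F$ also needs at most $2w$ one-handles, and there are at most $m+1$ pieces. Therefore
$$g(N)\le2w(2m+1)\le C^{\,r}$$
for a universal $C$. ∎

## 6. Degree-one maps that increase genus

The construction extends an observation of Boileau and Wang [BW1]: surgery on a null-homotopic knot gives a manifold with a degree-one map to the original one.

*Proof of Theorem D.* Put $n=g(N_0)$ and $r=r(N_0)$, and let $y_1,\dots,y_r$ generate $\pi_1N_0$. Stabilize a minimal Heegaard splitting $r$ times to obtain a splitting $N_0=V\cup V'$ of genus $n+r$.

Some free basis of $\pi_1V$ maps to $(x_1,\dots,x_n,1,\dots,1)$, where the $x_i$ generate $\pi_1N_0$. Nielsen moves transform this tuple as follows:
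$$(x_1,\dots,x_n,1,\dots,1)\to(x_1,\dots,x_n,y_1,\dots,y_r)\to(1,\dots,1,y_1,\dots,y_r).$$
Nielsen moves are realized by handle slides. So $\operatorname{int}V$ contains a genus $n$ handlebody $U$ such that $\pi_1U\to\pi_1N_0$ is trivial, and $V$ is obtained from a neighbourhood of $U$ by attaching $r$ one-handles. Choose $U'\subset\operatorname{int}V'$ in the same way. Then
$$Q=N_0\setminus\operatorname{int}(U\cup U')$$
is a cobordism between two genus $n$ surfaces, with $r$ one-handles and $r$ two-handles.

Take $k$ copies $U_i\cup Q_i\cup U_i'$ of $N_0$. Form $N=\#^kN_0$ using small balls centred on $\partial U_i'$ and $\partial U_{i+1}$, matching the hemispheres that lie in the handlebodies. Then $U_i'$ and $U_{i+1}$ merge into a genus $2n$ handlebody $Y_i$ whose inclusion in $N$ is null-homotopic, while $Q_i$ meets $Q_{i+1}$ in a disc.

Replace each $Y_i$ by $\Sigma\times I$, where $\Sigma$ has genus $n$ and one boundary circle, so that $Q_i$ and $Q_{i+1}$ become glued along entire boundary components. The result is a closed oriented manifold
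$$M\cong U_1\cup Q_1\cup Q_2\cup\dots\cup Q_k\cup U_k'.$$
It has a handle decomposition with $n+kr$ one-handles, so $g(M)\le n+kr$.

By homotopy extension, the identity of $N$ is homotopic to a map that is constant on each $Y_i$. Restrict this map to the complement of the $Y_i$, and extend it by the same constants over the copies of $\Sigma\times I$. The preimage of a generic point is unchanged, so the resulting map $M\to N$ has degree one.

Finally, take $N_0$ to be a Boileau–Zieschang manifold, with $r=2$ and $n=3$ [BZ]. By Haken's additivity of Heegaard genus, $g(N)=3k$, while $g(M)\le2k+3$. Thus $g(M)<g(N)$ for every $k\ge4$. ∎
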